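# Randomized List Update Below 8/5, and Optimal Use of Untrusted Advice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since 1995, the best known competitive ratio for randomized list update has been 8/5. We prove that there is a strictly $(8/5-\varepsilon)$-competitive algorithm, where $\varepsilon>0$ does not depend on the length of the list. We also show that list update with untrusted advice has no inherent trade-off between trusted and untrusted performance. With advice whose size is independent of the number of requests, the trusted ratio can approach the optimal randomized ratio while the untrusted ratio approaches the optimal deterministic ratio. Both are best possible for sublinear advice.

## 1. Introduction

In the list update problem, requests to the items of a list of length $m$ arrive online. Accessing position $i$ costs $i$ in the *full cost model* and $i-1$ in the *partial cost model*. The accessed item may then be moved forward at no cost (a free exchange). Any other exchange of adjacent items costs 1. Randomized algorithms face an oblivious adversary.

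### Previous results

Move-to-Front (MTF) is 2-competitive [14], which is optimal for deterministic algorithms on long lists. Irani [9] showed that randomization helps. The randomized ratio was lowered to $\sqrt3$ by Reingold, Westbrook and Sleator [13], and to the golden ratio by Albers [1]. In 1995, Albers, von Stengel and Werchner [2] reached $8/5$ with the algorithm COMB. This has remained the best bound; see [16] for a recent account.

The known lower bounds are $3/2$ in the full cost model [15] and $1.50115$ in the partial cost model [3]. Ambühl, Gärtner and von Stengel [4] proved that no *projective* algorithm beats $8/5$ in the partial cost model. An algorithm is projective if the order of two items depends only on the requests to those two items.

Angelopoulos, Dürr, Jin, Kamali and Renault [5] introduced untrusted advice. A deterministic algorithm is $(r,w)$-competitive if it is $r$-competitive with the best advice and $w$-competitive with every advice. As in their analysis of list update, $m$ is fixed and the ratios are asymptotic, so additive constants are allowed. Building on the $5/3$-competitive algorithm of Boyar et al. [7], they use two advice bits to achieve
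$$\Big(\tfrac53+\tfrac{5\beta}{6+3\beta},\ 2+\tfrac{2}{4+5\beta}\Big),\qquad 0\le\beta\le\tfrac12 .$$
They pose the general goal of determining the Pareto frontier of achievable pairs.

Mikkelsen [11, Theorem 2] proved that, for list update, $o(n)$ bits of trusted advice on $n$ requests give the same infimum of competitive ratios as randomization. So a trusted ratio below $8/5$ with sublinear advice requires beating COMB.

### New results

**Theorem 1.** There are an absolute constant $\varepsilon>0$ and a randomized online algorithm $\mathcal A$ such that
$$\mathbb E[\mathcal A(\sigma)]\le(8/5-\varepsilon)\,\mathrm{OPT}(\sigma)$$
for every list length, initial list and request sequence $\sigma$, in both cost models. The algorithm uses only free exchanges and runs in polynomial time, given coins of rational bias.

Let $c_m^{\rm rand}$ and $c_m^{\rm det}$ be the infima of the randomized and deterministic competitive ratios without advice, for lists of length $m$ in the full cost model.

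**Theorem 2.** For every $m$ and $\eta>0$ there is a deterministic $(c_m^{\rm rand}+\eta,\ c_m^{\rm det}+\eta)$-competitive algorithm whose number of advice bits depends only on $m$ and $\eta$. Conversely, every deterministic $(r,w)$-competitive algorithm with $o(n)$ advice bits has $r\ge c_m^{\rm rand}$ and $w\ge c_m^{\rm det}$.

The limiting Pareto frontier is therefore a single point. In particular, a trusted ratio below $8/5$ is compatible with an untrusted ratio of $2+\eta$.

The proof of Theorem 1 is an existence proof. It gives no numerical value for $\varepsilon$, and any value extracted from it would be extremely small. Theorem 2 uses more advice than the two bits of [5].

### Idea of the proof

At each request we flip a fair coin to choose between two standard moves. With independent coins, a mixture like that of COMB has ratio $8/5$. Correlating the coins changes the expected cost by a quadratic form (Section 2).

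If $8/5$ could not be beaten, there would be a generalized hard distribution with two properties (Section 3). The quadratic form would be positive semidefinite on everything computable online. Also, certain alternations between two items would almost surely continue.

Positive semidefiniteness lets us group requests online into clusters whose members all interact alike with later requests (Sections 4 and 5). This is an energy increment argument, as in Szemerédi's regularity lemma. The forced alternations, however, create a triangular pattern of interactions inside the clusters, which gives a contradiction (Section 6). The guiding fact is that large triangular matrices cannot be written as inner products of bounded vectors [10]. We prove directly the online version that we need.

## 2. A family of algorithms

Sections 2–6 use partial costs. The full cost statement follows, because full costs add the number of requests to the cost of every algorithm. An *instance* is an initial list of any length together with a request sequence. Constants never depend on the instance.

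### Switches

If the initial list is $v_1,\dots,v_m$, prepend the *dummy* requests $v_mv_m\cdots v_1v_1$. They are not served. All other requests are *real*.

We identify a request with its time. Let $r^-$ and $r^+$ be the previous and next requests to the same item as $r$. If there is no next request, put $r^+=\infty$, and let $\infty^+=\infty$. For real $r$, both $r^-$ and $r^{--}$ exist.

A *switch* is a pair $(a,b)$ with $b$ real and
$$b^-<a<b<a^+ .$$
Thus $a$ and $b$ request different items and are consecutive among the requests to those two items. For a switch $(a,b)$:

- Its *successor* $(b,a^+)$ is a switch exactly when $a^+<b^+$. Otherwise $(a,b)$ is *terminal*.
- Its *predecessor* $(b^-,a)$ is a switch exactly when $a^-<b^-$. This inequality forces $a$ to be real, since the two dummies of an item are adjacent.

The switches therefore form chains. The *index* of a switch is its position in its chain. Let $S_j$ be the number of switches of index $j$, so $S_1\ge S_2\ge\cdots$. Define
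$$M=\sum_{j\ge1}S_j,\qquad B=\sum_{j\text{ odd}}S_j,\qquad G=B-S_1,\qquad D=\sum_{j\ge3\text{ odd}}(S_j-S_{j+1}).$$
Here $D$ counts the terminal switches of odd index at least 3. We have $M\le2B$ and $\sum_{j\ge3}S_j=2G-D$.

For real $b$, let $d(b)$ be the number of distinct items requested strictly between $b^-$ and $b$. This is the number of switches ending at $b$, so $M=\sum_b d(b)$.

The next lemma is the standard pairwise lower bound; see [6, 9, 2].

**Lemma 3.** $\mathrm{OPT}\ge B$.

*Proof.* Charge each unit of cost to a pair of items. It is either a paid exchange of the pair, or an access to one of them while the other is in front.

Consider a switch $(a,b)$. If the item of $a$ is behind the item of $b$ at access $a$, the pair is charged there. Otherwise the item of $a$ is in front; this includes the case that $a$ is a dummy. It stays in front until access $b$ unless the pair undergoes a paid exchange. So the pair is charged at least once during $[a,b]$. For a fixed pair, the switches of odd index occupy disjoint time intervals. ∎

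### Keys and signs

We use the critical-request representation of [4]. Each item has a key, initially its second dummy request, and the list is sorted by decreasing key.

At a real request $r$, choose a sign $\zeta_r$. Set the key of the item to $r$ if $\zeta_r=1$, and to $r^-$ if $\zeta_r=-1$. Keys never decrease, so only free exchanges are needed. Always choosing $1$ gives MTF. Always choosing $-1$ gives a version of TIMESTAMP [1], which we call TS.

Call a switch $(a,b)$ *inverted* if the item of $a$ is in front of the item of $b$ just after $b$ is served. Comparing keys shows:

- A switch of index 1 is inverted exactly when $\zeta_b=-1$.
- A switch of index at least 2 is inverted exactly when $\zeta_a=1$ and $\zeta_b=-1$.

Put $\tau(e)=1$ if the switch $e$ is terminal, and $\tau(e)=-1$ otherwise. Then
$$\text{cost}\le M+\sum_{e\text{ inverted}}\tau(e). \tag{1}$$
To see this, fix a pair of items. The more recently requested item is in front, unless the last two requests to the pair form an inverted switch. Without an inversion, the next request to the pair costs 1 exactly when it completes a switch. An inversion saves 1 if the chain continues, and adds at most 1 if it ends.

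The sum of $\tau$ over switches of index 1 is $A_1=S_1-2S_2$. Its sum over all other switches is $A_2=S_2-\sum_{j\ge3}S_j$.

Let $\mathcal A_*$ run MTF or TS, each with probability $1/2$. By (1), its expected cost is at most $M+A_1/2$, which is at most
$$U_*:=\tfrac32B+\tfrac12G. \tag{2}$$

### Correlated signs

Define a symmetric kernel $K$ on real requests. If $(a,b)$ is a switch of index at least 2, put
$$K(a,b)=K(b,a)=\begin{cases}+1&\text{if $(a,b)$ is not terminal,}\\-1&\text{if $(a,b)$ is terminal.}\end{cases}$$
All other values are 0, including $K(a,a)$ and $K(a,\infty)$. For sets of requests, write $K(X,Y)=\sum_{x\in X,\,y\in Y}K(x,y)$.

A *test* $f$ assigns to each real request $r$ a finitely supported rational vector $f(r)$, whose coordinates are indexed by strings called *names*. We require two things:

- $f(r)$ is computable in polynomial time from the initial list and the requests up to and including $r$.
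- $\|f(r)\|_1$ is bounded by a constant.

Tests form a vector space over $\mathbb Q$. For tests $f,g$, define
$$Q(f,g)=\sum_{a,b}K(a,b)\,f(a)\cdot g(b),$$
where the sum is over ordered pairs. This is a function of the instance, of absolute value $O(M)$.

Suppose $\|f(r)\|_1\le1$ always. Algorithm $\mathcal A_f$ runs TS with probability $1/5$, as COMB does. Otherwise it gives each name $\nu$, when first used, an independent uniform sign $\xi_\nu$. Conditionally on $\xi$, it chooses the signs $\zeta_r$ independently, with means $\xi\cdot f(r)$.

In this second branch, $\mathbb E\zeta_r=0$, and $\mathbb E\zeta_a\zeta_b=f(a)\cdot f(b)$ for $a\ne b$. So a switch of index 1 is inverted with probability $1/2$, and any other switch $(a,b)$ with probability $(1-f(a)\cdot f(b))/4$. By (1), the expected cost of $\mathcal A_f$ is at most
$$U_f:=M+\tfrac35A_1+\tfrac15A_2+\tfrac1{10}Q(f,f)=\tfrac85B-\tfrac45D+\tfrac1{10}Q(f,f). \tag{3}$$

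**Proposition 4.** Some finite convex combination $U$ of $U_*$ and the functions $U_f$ satisfies $\sup U/B<8/5$, where the supremum is over all instances with $B>0$.

This implies Theorem 1. Perturb the weights to rationals, choose one of the finitely many algorithms with these probabilities, and apply Lemma 3. If $B=0$, there are no switches and the cost is zero by (1).

**Through the end of Section 6, assume that Proposition 4 is false.**

## 3. A generalized hard distribution

Consider the real functions $U$ on instances with $B>0$ for which the norm $\sup|U|/B$ is finite. By assumption, the convex hull of the functions (2) and (3) is disjoint from the open convex set
$$\mathcal O=\{U:\sup U/B<8/5\}.$$
The Hahn–Banach separation theorem gives a nonzero linear functional $\Phi$ whose values on $\mathcal O$ are at most its values on this convex hull.

If $U\ge0$, then $-tU\in\mathcal O$ for all $t>0$, and so $\Phi(U)\ge0$. Since $\Phi$ is positive and nonzero, $\Phi(B)>0$. Normalize so that $\Phi(B)=1$. Since $tB\in\mathcal O$ for all $t<8/5$, we get
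$$\Phi(U_*)\ge 8/5\qquad\text{and}\qquad\Phi(U_f)\ge8/5 .$$
One can think of $\Phi$ as expectation under a hard distribution, as in Yao's principle. We use only its linearity and positivity.

Applying these inequalities to $U_*$ and to $f=0$ gives
$$\Phi(G)\ge\tfrac15,\qquad \Phi(D)=0,\qquad \Phi(M)\le2. \tag{4}$$
Define $\langle f,g\rangle=\Phi(Q(f,g))$. By (3) and scaling, $\langle f,f\rangle\ge0$ for every test. Hence
$$\langle f,g\rangle^2\le\langle f,f\rangle\langle g,g\rangle. \tag{5}$$

**Lemma 5.** If each coordinate of a test $f$ is nonzero on at most a constant number of requests, then $\langle f,f\rangle=0$.

*Proof.* Write $f$ as a finite sum $\sum_t f_t$, where $f_t$ keeps only the $t$-th nonzero value of each coordinate. Since $K(a,a)=0$, we have $Q(f_t,f_t)=0$. Now apply (5). ∎

## 4. Blocks of requests

We first describe a way to summarize recent history.

**Labels.** Take at most $N$ items, a point in time, and positive integers $J,q$. Collect the last $J$ requests to each item, or all its requests if it has fewer. Sort these requests and cut them into at most $q$ consecutive groups of size at most $\lceil JN/q\rceil$. The *$(J,q)$-label* of an item lists the groups of its requests. There are at most $(q+1)^J$ labels.

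Two labels are *separated* if they share no group. In that case, the labels determine how the last $J$ requests of the two items interleave. Each collected request shares its group with at most $JN/q$ others, so
$$\#\{\text{ordered pairs of distinct items with non-separated labels}\}\le J^2N^2/q. \tag{6}$$

**Lemma 6.** There are a constant $c$ and a polynomial-time online rule that creates *blocks* as follows. Block $i$ is created at a request $t_i$. It is given a power of two $N_i$ and a set of at most $N_i$ *candidate* items. It then selects online a set $Y_i$ of requests, each of which is the first request to a candidate at or after $t_i$. The following hold.

- **(Y1)** $\sum_iN_i^2\le cM$, and each request lies in at most $c$ of the sets $Y_i$.
- **(Y2)** $z^{--}<y^-$ for all $y,z\in Y_i$.
- **(Y3)** Call $y\in Y_i$ *early* if $y^+<\max Y_i$. Then $\Phi\big(\sum_iN_i\cdot\#\{\text{early }y\in Y_i\}\big)=0$.
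- **(Y4)** $\Phi\big(\sum_iK(Y_i,Y_i)\big)>0$.

*Proof.*

**Safe switches.** If $\Phi(S_3)>0$, call the switches of index exactly 3 *safe*. Otherwise, call all switches of index at least 3 safe. Let $S$ be the number of safe switches, and $V$ the number of terminal safe switches. In the first case $V\le D$. In the second case $V=S_3$ and $S\ge G$. By (4), in both cases
$$\Phi(S)>0,\qquad\Phi(V)=0 .$$

A switch $(x,y)$ has index at least 3 exactly when
$$y^{--}<x^-<y^-. \tag{7}$$
It has index exactly 3 when, in addition, $y^{--}<x^{--}$. So safety depends only on how $x^{--},x^-$ interleave with $y^{--},y^-$.

**Phases.** For each $k\in\{1,2,4,\dots\}$, cut the real requests greedily into *$k$-phases*: maximal intervals containing at most $k$ distinct items. A phase is *complete* if another request follows it.

A complete 1-phase is followed by a request with $d\ge1$. For $k\ge2$, a complete $k$-phase contains at least $k/2$ requests with $d\ge k/2$, because the first request to its $j$-th distinct item has $d\ge j-1$. Hence
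$$\sum_k k^2\cdot\#\{\text{complete $k$-phases}\}\le M+\sum_r\ \sum_{k\le2d(r)}2k\le9M. \tag{8}$$

**Construction.** We will choose a large power of two $H$, then a large integer $q$, then a small rational $\rho>0$.

The *scale* of a request $x$ with $d(x)\ge1$ is the least $k\in\{1,2,4,\dots\}$ with $d(x)<2Hk$. It satisfies $k\le d(x)$ and $k-1\le d(x)/H$.

The *pool* of a $k$-phase consists of the $N=2Hk$ items most recently requested before the phase, or all items if there are fewer. Give the pool $(2,q)$-labels at the start of the phase. A request $x$ of scale $k$ is the first request to its item in its $k$-phase, since $d(x)\ge k$. Its item lies in the pool, since $d(x)<N$.

Let $i$ be a triple consisting of $k$, a $k$-phase and a label $\lambda$. Let $X_i$ be the set of requests of scale $k$ in this phase whose items have label $\lambda$. The sets $X_i$ are disjoint, and membership is decided online.

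When the request $t_i$ following the phase arrives, create block $i$ with $N_i=2Hk$. Its candidates are the pool items that were not requested in the phase and whose labels are separated from $\lambda$ and interleave with it in the safe way. Here $\lambda$ plays the role of $x$ in (7).

Let $y$ be the first request to a candidate at or after $t_i$. Put $y$ in $Y_i$ if
$$d(y)\le HN_i\qquad\text{and}\qquad\#\{x\in X_i:x^+>y\}\ge\rho N_i. \tag{9}$$
Both conditions can be checked at time $y$. For $x\in X_i$ and $y\in Y_i$, the pair $(x,y)$ is a safe switch if $x^+>y$, and is not a switch otherwise.

**Proof of (Y1)–(Y3).** By (8), $\sum_iN_i^2\le36H^2(q+1)^2M$. If $y\in Y_i$, then by (9) at least a $\rho/H$ fraction of the switches ending at $y$ start in $X_i$. So $y$ lies in at most $H/\rho$ of the sets $Y_i$. This proves (Y1).

For $y,z\in Y_i$ and any $x\in X_i$, the choice of candidates gives $z^{--}<x^-<y^-$. This proves (Y2).

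Suppose $y$ is early. Applying (9) to $\max Y_i$ gives at least $\rho N_i$ requests $x\in X_i$ with $x^+>y^+$. Each such $(x,y)$ is a terminal safe switch. So the sum in (Y3) is at most $V/\rho$, which proves (Y3).

**Proof of (Y4).** We count the safe switches $(x,y)$ that lie in no $X_i\times Y_i$. By (7), $d(x)\ge1$. Let $k$ be the scale of $x$, and let $x\in X_i$. There are four ways to be missed.

1. *The item of $y$ is requested in the $k$-phase of $x$.* There are at most $k-1\le d(x)/H$ such switches for each $x$, hence at most $M/H$ in total. In the remaining cases the phase is complete, and $y$ is the first request to its item after the phase. That item is in the pool because $x^-<y^-$.
2. *The two labels are not separated.* By (6) and (8), there are at most $144H^2M/q$ such switches. In the remaining cases the item of $y$ is a candidate of block $i$.
3. *The first condition of (9) fails.* Then $d(x)<d(y)/H$. Fix $y$, and list in time order the requests $x$ for which $(x,y)$ is safe. The $j$-th has $d(x)\ge j$, since the interval from $x^-$ to $x$ contains $y^-$ and the earlier listed requests. So there are at most $M/H$ such switches in total.
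4. *The second condition of (9) fails.* There are at most $\rho\sum_iN_i^2$ such switches.

Therefore
$$\sum_iK(X_i,Y_i)\ge S-2V-\Big(\frac2H+\frac{144H^2}q+36\rho H^2(q+1)^2\Big)M .$$
Choose $H,q,\rho$, in this order, so that the right side has positive $\Phi$-value.

Let $f_X$ and $f_Y$ be the tests whose $i$-th coordinates are the indicators of $X_i$ and $Y_i$. We have shown $\langle f_X,f_Y\rangle>0$. By (5), $\langle f_Y,f_Y\rangle>0$, which is (Y4). ∎

Fix these blocks, and put $\Lambda=\Phi(\sum_iN_i^2)$.

## 5. Online clustering

### Types of pairs

Let $y<z$ lie in $Y_i$. Take the requests to their two items before $t_i$, and append $y,z$. Let $\iota(y,z)$ be the index of the final switch of this sequence. If $y$ is not early, then $(y,z)$ is a switch of the actual instance, with this index. By (Y2) and (7), $\iota(y,z)\ne2$.

Given an integer $J\ge5$, the *type* of $(y,z)$ is

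- *nested* if $\iota=1$;
- *even* if $\iota$ is even and $4\le\iota<J$;
- *forced* if $\iota\ge3$ is odd, or if $\iota\ge J$.

The type is known at time $z$. Given that $y<z$, it is determined by how the last $J$ requests before $t_i$ to each of the two items interleave.

### The hierarchy

Set $W_0=\delta_0=1$. Given $W=W_\ell$, define the parameters of depth $\ell$ by
$$J=(\ell+5)W,\qquad q=(\ell+1)WJ^2,\qquad L=2(q+1)^J .$$
Let $\gamma$ be a power of $1/2$ with $\gamma L\le2^{-\ell-2}$, and set
$$R=1/\gamma+L,\qquad W_{\ell+1}=RW_\ell,\qquad\delta_{\ell+1}=\gamma\delta_\ell .$$
Since $R\gamma=1+\gamma L$, we have $W_\ell\delta_\ell\le e^{1/2}<2$ for all $\ell$.

At depth $\ell$, each $Y_i$ is partitioned online into $W_\ell$ *clusters*. Clusters may be empty, and each has size at most $\max(1,\delta_\ell N_i)$. The only cluster at depth 0 is $Y_i$.

A cluster $C$ of depth $\ell$ is refined as follows, using the parameters of depth $\ell$. For $y\in C$, let $C_{<y}$ be the set of earlier elements of $C$, and define
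$$F(y)=\{x\in C_{<y}:(x,y)\text{ is forced}\},\qquad \bar F(y)=C_{<y}\setminus F(y),$$
$$T=\{y\in C:|F(y)|>|\bar F(y)|\}.$$
Give the candidates of the block $(J,q)$-labels, using the requests before $t_i$. The *color* of $y$ consists of the label of its item and the bit saying whether $y\in T$. There are at most $L$ colors, and the color of $y$ is known at time $y$.

Cut each color class, in time order, into groups of size $\max(1,\delta_{\ell+1}N_i)$. The last group of each color may be incomplete. There are at most $R$ groups. Number them in order of their first elements, and pad with empty sets, to obtain the *children* $C_1,\dots,C_R$ of $C$.

For each fixed depth, this construction is online and takes polynomial time.

### Energy

Define
$$E_\ell=W_\ell\,\Phi\Big(\sum_CK(C,C)\Big),$$
where the sum is over the clusters of depth $\ell$ in all blocks. Since $K(C,C)\le|C|(|C|-1)\le|C|\delta_\ell N_i$, we have $E_\ell\le2\Lambda$.

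Let $f_\ell$ be the test whose coordinate named $(C,j)$ is $\mathbf 1_{C_j}-\frac1R\mathbf 1_C$. Expanding gives
$$Q(f_\ell,f_\ell)=\sum_C\Big(\sum_jK(C_j,C_j)-\frac1RK(C,C)\Big).$$
Hence
$$E_{\ell+1}-E_\ell=W_\ell R\,\langle f_\ell,f_\ell\rangle\ge0. \tag{10}$$
So the energies are bounded and nondecreasing. Together with (Y4), this gives
$$E_\ell\ge E_0>0,\qquad E_{\ell+1}-E_\ell\to0. \tag{11}$$

### Averages and negligible quantities

At depth $\ell$, call block $i$ *large* if $\delta_{\ell+1}N_i\ge1$. For fixed $\ell$, the other blocks have bounded size, so by Lemma 5 they contribute zero to $E_\ell$. From now on we consider only large blocks.

For a cluster of a large block, write $n=\delta_\ell N_i$. Then $|C|\le n$, a full child has $\gamma n$ elements, and $1/n\le\gamma$.

For a bounded quantity $\varphi(C)$, define
$$\mu_\ell(\varphi)=W_\ell\,\Phi\Big(\sum_Cn^2\varphi(C)\Big),$$
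where the sum is over the clusters of depth $\ell$ in large blocks. This functional is positive and linear, and
$$\mu_\ell(1)\le4\Lambda,\qquad\mu_\ell\big(K(C,C)/n^2\big)=E_\ell. \tag{12}$$

Let $\psi(C)$ be defined at all depths, with $\psi=O(n^a)$ uniformly. We write
$$\psi=\tilde o(n^a)\qquad\text{if}\qquad\mu_\ell(|\psi|/n^a)\to0\ \text{ as }\ell\to\infty .$$
Such estimates can be added, and can be multiplied by $O(n^b)$ quantities. Quantities that are $O(\gamma Ln^a)$ or $O(n^{a-1})$ are $\tilde o(n^a)$.

We can also take roots. If $\psi\ge0$, $b\ge1$ and $\psi^b=\tilde o(n^{ab})$, then $\psi=\tilde o(n^a)$. This follows from $u\le\eta+u^b/\eta^{b-1}$, which holds for all $u\ge0$ and $\eta>0$.

By (11) and (12), we will have a contradiction once we prove
$$K(C,C)\le\tilde o(n^2). \tag{13}$$

### Exceptional pairs

Call a pair $y<z$ in $C$ *exceptional* if either

- $y$ is early; or
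- $(y,z)$ or one of the next two switches in its chain is terminal, and that terminal switch has odd index at least 3, or has index at least $J$.

**Lemma 7.** A cluster has $\tilde o(n)$ early elements, $\tilde o(n^2)$ exceptional pairs, and $\tilde o(n^2)$ pairs with non-separated labels.

*Proof.* The first claim follows from (Y3), since $n\le N_i$.

An instance has at most $D+M/J$ terminal switches of the stated kind. By (Y1), each is responsible for at most $3c$ exceptional pairs over all clusters. By (4), their contribution to the normalized average is at most $3cW_\ell\Phi(D+M/J)\le6c/(\ell+5)$, which tends to zero.

By (6), non-separated pairs contribute at most $W_\ell J^2\Lambda/q=\Lambda/(\ell+1)$, which also tends to zero. ∎

Call a pair $y<z$ *overlapping* if $y^+<z^+<y^{++}$. A non-exceptional pair $y<z$ has the following properties.

- **(P1)** If it is nested, then $K(y,z)=0$.
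- **(P2)** If it is even, then $K(z,y^+)=\max\{K(y,z),0\}$.
- **(P3)** If it is forced, then $K(y,z)=1$ and $y^+<z^+$. If it is also overlapping, then $K(z,y^+)=1$ and $y^{++}<z^{++}$. If it is forced and not overlapping, then $K(z,y^+)=-1$.

Property (P1) is the definition of $K$. For (P2), either $(y,z)$ is terminal and $(z,y^+)$ is not a switch, or $(z,y^+)$ is a switch of odd index and so is not terminal. For (P3), $(y,z)$ is not terminal. Its successor $(z,y^+)$ is non-terminal exactly when the pair is overlapping. In that case $(y^+,z^+)$ has index $\iota+2$, so it is not terminal either.

Also, by the definition of a switch, every $y\in C$ satisfies
$$K(C_{<y},y^+)=0. \tag{14}$$

### A mixing lemma

A set *splits* a child if it contains some but not all of its elements. A family $(P(y))_{y\in C}$ of subsets of $C$ is *smooth* if there are only $\tilde o(n^2)$ pairs $(y,z)$ for which $P(y)$ splits the child containing $z$.

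Smooth families are closed under intersections and complements. The following families are smooth.

- The constant family $T$, because $T$ is a union of children.
- The family $C\cap I(y)$, for arbitrary time intervals $I(y)$. Children of one color occupy disjoint time ranges, so each $I(y)$ splits at most $2L$ children. These contain at most $2L\gamma n$ elements.
- The elements before $y$, or those after $y$, that form a pair of a given type with $y$. All but at most $L$ children lie entirely on one side of $y$. Such a child is not split if its label is separated from that of $y$. Now apply Lemma 7.

The next lemma says that smooth subsets of a cluster have the same average interaction with a later request.

**Lemma 8.** Let $r(y)=y$ for all $y$, or let $r(y)=y^+$ for all $y$. Let $P(y)$ and $Z(y)$ be smooth families consisting of requests before $r(y)$, and let $s(y)\in[0,1]$ be rational. Suppose that, at each fixed depth, these are computable in polynomial time at time $r(y)$ whenever $r(y)<\infty$. Then
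$$\mu_\ell\Big(n^{-3}\sum_{y\in C}s(y)\Big[\,|Z(y)|\,K(P(y),r(y))-|P(y)|\,K(Z(y),r(y))\Big]\Big)\longrightarrow0 .$$

*Proof.* Terms with $r(y)=\infty$ vanish, and we omit them. Define a function on $C$ by
$$w_y=\frac{s(y)}n\big(|Z(y)|\mathbf 1_{P(y)}-|P(y)|\mathbf 1_{Z(y)}\big).$$
It takes values in $[-1,1]$ and has sum zero. Put
$$w_{y,j}=\frac1{\gamma n}\sum_{z\in C_j}w_y(z).$$
These numbers are known at time $r(y)$. They satisfy $|w_{y,j}|\le1$ and $\sum_jw_{y,j}=0$.

If $C_j$ is full and is split by neither $P(y)$ nor $Z(y)$, then $w_y$ equals $w_{y,j}$ on $C_j$. Incomplete children contain at most $L\gamma n$ elements in total. By smoothness, the expression in the lemma therefore differs by $o(1)$ from
$$\mu_\ell\Big(n^{-2}\sum_y\sum_jw_{y,j}K(C_j,r(y))\Big). \tag{15}$$

Let $g$ be the test whose coordinate $(C,j)$, for $C$ in a large block, has value $w_{y,j}$ at $r(y)$ for each $y\in C$, and is zero elsewhere. By (Y1), its $\ell_1$-norm is at most $cR$, which is a constant at each depth. Since $\sum_jw_{y,j}=0$, the quantity (15) equals $W_\ell\langle f_\ell,g\rangle$.

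Each coordinate of $g$ is bounded by 1 and supported on at most $n$ requests. So (12) gives $\langle g,g\rangle\le4\Lambda R/W_\ell$. By (5), (10) and (11),
$$\big(W_\ell\langle f_\ell,g\rangle\big)^2\le4\Lambda(E_{\ell+1}-E_\ell)\longrightarrow0. \qquad∎$$

We will use the following consequence. If the sum over $y$ in Lemma 8, or its negative, is at least $\psi-\tilde o(n^3)$ for some $\psi\ge0$, then $\psi=\tilde o(n^3)$.

## 6. The contradiction

### Step 1: there are $\tilde o(n^2)$ even pairs with $K=1$

Let $u(y)$ be the number of $z>y$ in $C$ such that $(y,z)$ is even and $K(y,z)=1$. Apply Lemma 8 with $r(y)=y^+$, $s=1$, $Z(y)=C_{<y}$, and
$$P(y)=\{z\in C:y<z<y^+,\ (y,z)\text{ is even}\}.$$
By (P2), (14) and Lemma 7,
$$\sum_y|C_{<y}|\,u(y)=\tilde o(n^3).$$
For any fixed $\eta>0$, treating the first $\lceil\eta n\rceil$ elements of $C$ separately gives
$$\sum_yu(y)\le(\eta n+1)n+\frac1{\eta n}\sum_y|C_{<y}|\,u(y).$$
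Since $\eta$ is arbitrary, $\sum_yu(y)=\tilde o(n^2)$.

### Step 2: reduction to $T$

By Step 1, (P1), (P3) and Lemma 7, forced pairs have $K=1$ and all other pairs have $K\le0$, apart from $\tilde o(n^2)$ pairs.

Apply Lemma 8 with $r(y)=y$, $s=1$, $P=F$ and $Z=\bar F$. It gives
$$\sum_y|F(y)|\,|\bar F(y)|=\tilde o(n^3).$$
Let $a(y)=\min\{|F(y)|,|\bar F(y)|\}$. Then $(\sum_ya(y))^2\le n\sum_ya(y)^2=\tilde o(n^4)$, so $\sum_ya(y)=\tilde o(n^2)$.

For $y\notin T$ we have $a(y)=|F(y)|$. Therefore
$$K(C,C)\le2\sum_y|F(y)|+\tilde o(n^2)\le2n|T|+\tilde o(n^2). \tag{16}$$

Call a pair in $T$ *regular* if it is forced and non-exceptional. Let $I$ be the number of irregular pairs in $T$. For $y\in T$ we have $a(y)=|\bar F(y)|$, so
$$I=\tilde o(n^2). \tag{17}$$

### Step 3: $T$ has $\tilde o(n^2)$ overlapping pairs

For $y\in T$, let $v(y)$ be the number of $x<y$ in $T$ such that $(x,y)$ is overlapping. This condition reads $x^+<y^+<x^{++}$, so $v(y)$ is known at time $y^+$.

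Fix a rational $\eta\in(0,1)$, and let $h=\lceil\eta^2n\rceil$. For $y\in T$, let $P(y)$ consist of those of the next $h$ elements of $T$ that precede $y^+$, and let $s(y)=v(y)/n$. For $y\notin T$, let $P(y)=\emptyset$ and $s(y)=0$. Each $P(y)$ is the intersection of $T$ with a time interval, so the family is smooth.

Apply Lemma 8 with $r(y)=y^+$ and $Z(y)=C_{<y}$. By (14),
$$\mu_\ell\Big(n^{-4}\sum_{(x,y,z)}|C_{<y}|\,K(z,y^+)\Big)\to0. \tag{18}$$
The sum is over triples in which $x<y$ is an overlapping pair in $T$ and $z\in P(y)$.

Call such a triple *bad* if $K(z,y^+)\ne1$. We bound the number of bad triples. At most $2nI$ triples have $(x,y)$ or $(y,z)$ irregular. For any other bad triple, (P3) gives
$$y^+<x^{++}<y^{++}\le z^+. \tag{19}$$

Fix $x$, and let $A=\{y\in T:y^+<x^{++}\}$. Let $A'$ consist of the first $|A|$ elements of $T$, and put $t=|A\setminus A'|=|A'\setminus A|$. Any $y\in A'\setminus A$ and $z\in A\setminus A'$ satisfy $y<z$ and $z^+<y^+$. By (P3), such a pair is irregular. Hence $t^2\le I$.

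A triple satisfying (19) has $y\in A$ and $z\notin A$, with $z$ among the next $h$ elements of $T$ after $y$. At most $2th$ of these pairs $(y,z)$ have $y\in A\setminus A'$ or $z\in A'\setminus A$. The others have $y\in A'$ and $z\notin A'$, and there are at most $h^2$ of them.

By (17), the number of bad triples is thus at most
$$nh^2+2nh\sqrt I+2nI=\eta^4n^3+\tilde o(n^3).$$
Replacing $K(z,y^+)$ by 1 in (18) changes each bad term by at most $2n$. By (12),
$$\limsup_\ell\ \mu_\ell\Big(n^{-4}\sum_{y\in T}v(y)\,|C_{<y}|\,|P(y)|\Big)\le8\Lambda\eta^4 .$$

Every $y\in T$ satisfies $|C_{<y}|\,|P(y)|\ge\eta^3n^2$, unless it is early, among the first $\lceil\eta n\rceil$ elements of $C$, or among the last $h$ elements of $T$. There are at most $(\eta+\eta^2)n+\tilde o(n)$ such exceptions, and $v(y)\le n$. Hence
$$\limsup_\ell\ \mu_\ell\Big(n^{-2}\sum_{y\in T}v(y)\Big)\le8\Lambda\eta+4\Lambda(\eta+\eta^2).$$
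Letting $\eta\to0$ proves the claim.

### Step 4: $T$ is negligible

By (17), Step 3 and (P3), all but $\tilde o(n^2)$ pairs $y<z$ in $T$ satisfy $z<y^+$ and $K(z,y^+)=-1$.

Apply Lemma 8 with $r(y)=y^+$, $s=\mathbf 1_T$, $Z(y)=C_{<y}$, and $P(y)=\{z\in T:y<z<y^+\}$. Using (14), we obtain
$$\binom{|T|}3\le\sum_{y\in T}|C_{<y}|\cdot\#\{z\in T:z>y\}=\tilde o(n^3).$$
Thus $|T|=\tilde o(n)$. Now (16) gives (13), which is the desired contradiction.

This proves Proposition 4, and with it Theorem 1. ∎

## 7. Untrusted advice: proof of Theorem 2

This section uses full costs and its own notation. Let $n$ be the number of requests, so $\mathrm{OPT}\ge n$.

**Lower bounds.** Fixing the advice gives a deterministic algorithm without advice, so $w\ge c_m^{\rm det}$. The bound $r\ge c_m^{\rm rand}$ is the theorem of Mikkelsen stated in the introduction.

**Segments and options.** For the upper bound, fix an $r$-competitive randomized algorithm $\mathcal R$ and a $w$-competitive deterministic algorithm $\mathcal D$, with $r$ and $w$ within $\eta/2$ of the respective infima. We may assume that neither makes more than $m^2$ paid exchanges between consecutive accesses. Constants in $O(\cdot)$ may depend on $m$, $\mathcal R$ and $\mathcal D$, but not on the integer parameters $t,h,p$ introduced below.

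Cut the input into *segments* of $t$ requests; the last may be shorter. We simulate $\mathcal D$ throughout. At the start of each segment we reset our list to that of $\mathcal D$, at cost $O(1)$.

We then serve the segment using one of finitely many *options*. An option is either to copy $\mathcal D$, or to run a deterministic online algorithm for sequences of length at most $t$. Because of the resets, the cost of an option on a segment does not depend on our earlier choices.

Restarting $\mathcal R$ on a segment is a distribution over options. Its expected cost is at most $r$ times the cost that OPT incurs on that segment, plus $O(1)$. The additive term also covers the difference between the starting lists. By averaging, for any set of segments, the best single option for that set satisfies two bounds:

- It costs no more than $\mathcal D$ does on those segments.
- It costs at most $r$ times the cost of OPT on those segments, plus $O(1)$ per segment.

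**The algorithm.** We use a geometric scale with an advised offset, as in the bidding strategy of [5]. Fix $h\ge3$ and $p\ge1$. The advice encodes an offset $a\in\{0,\dots,h-1\}$ and options $o_1,\dots,o_p$. Invalid strings are replaced by a fixed valid one.

Group the segments into *eras* $e=0,1,2,\dots$. Era $e$ consists of $p$ *epochs*, each of $2^{a+he}$ segments. In epoch $j$ of an era, use option $o_j$. If the option costs more than $\mathcal D$ over that epoch, copy $\mathcal D$ for the rest of the era.

Let $s$ be the number of segments. Inputs with $s\le p2^h$ are covered by the additive constant, so assume $s>p2^h$. Then $st\le2n$, and the resets cost $O(n/t)$ in total.

**Arbitrary advice.** In each era, at most one epoch costs more than $\mathcal D$. Let $e$ be the last era. Then $e\ge1$ and $s\ge p2^{a+h(e-1)}$. So the expensive epochs contain at most $2\cdot2^{a+he}\le2^{h+1}s/p$ segments. The total cost is at most
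$$\mathcal D(\sigma)+O\big(n2^h/p+n/t\big).$$

**Correct advice.** Choose the integer $g$ with $p2^{g-1}<s\le p2^g$, and write $g=a+he$ with $0\le a<h$. The eras before $e$ contain at most $2p2^{g-h}<2^{2-h}s$ segments, and the input ends in era $e$.

Let $o_j$ be the best option for the part of the input that lies in epoch $j$ of era $e$. No epoch of that era then costs more than $\mathcal D$, so the advice is followed throughout the era. The total cost is at most
$$r\cdot\mathrm{OPT}(\sigma)+O\big(n2^{-h}+n/t\big).$$

Choose $t$ and $h$ large, and then $p$ large, so that both error terms are at most $\eta n/2\le(\eta/2)\,\mathrm{OPT}$. The length of the advice depends only on $m$ and $\eta$. ∎
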